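\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{MonThm}{Theorem}
\newtheorem{MonCoro}[MonThm]{Corollary}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem*{CiteThm}{Theorem}
\theoremstyle{definition}
\newtheorem*{defi}{Definition}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\g}{\mathfrak g}
\newcommand{\GL}{\mathrm{GL}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Inn}{Inn}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Tr}{Tr}

\title[Finite braid group orbits in higher rank]{Totally quasi-unipotent representations and finite braid group orbits in higher rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study linear representations of surface groups that have a finite mapping class group orbit, or that are \emph{totally quasi-unipotent}, meaning that the eigenvalues of all simple closed curves are roots of unity. In both cases we show that the number of punctures seen by the semisimple part of the image is bounded in terms of the rank alone. For punctured spheres, this extends to every rank the boundedness statement in Tykhyy's conjecture, which was known in rank $2$. We also show that totally quasi-unipotent representations of given rank are virtually solvable in large genus. It follows that the Grothendieck--Katz $p$-curvature conjecture holds in rank $r$ on generic curves whose genus is large with respect to $r$. The proof rests on an adelic counterpart of the area bound satisfied by the super-maximal representations of Deroin and Tholozan.
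\end{abstract}

\maketitle

\section*{Introduction}

\subsection{Overview}
Denote by $\Sigma_{g,n}$ the oriented surface of genus $g$ with $n$ punctures. Its pure mapping class group acts on the conjugacy classes of representations $\rho:\pi_1(\Sigma_{g,n})\to\GL_r(\C)$. When $g=0$ this is the action of the pure braid group, whose finite orbits give the algebraic solutions of the Schlesinger equations.

In rank $2$ these orbits are understood. The case $n=4$ was settled by Lisovyy and Tykhyy \cite{LT}, after work of Dubrovin and Mazzocco \cite{DM} among others. Tykhyy \cite{Tykhyy} conjectured a classification for all $n$, which was established by Lam--Landesman--Litt \cite{LLL} and Bronstein--Maret \cite{BM}. Its most striking feature is that a Zariski dense representation with non scalar peripherals can have a finite orbit only if $n\leq 6$. Positive genus was treated by Biswas--Gupta--Mj--Whang \cite{BGMW}.

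In higher rank, Landesman and Litt \cite{LLcanonical} proved that a representation with finite orbit has finite image as soon as $g\geq r^2$. In smaller genus, and above all on punctured spheres, little is known: see the survey \cite{Litt}, and \cite{BLM} for fixed points in $\mathrm{PU}(2,1)$. In particular, to our knowledge, it was open for every $r\geq3$ whether the number of punctures is bounded as it is in rank $2$. We prove here that it is.

The Hodge theoretic approach of \cite{LLcanonical} meets a real obstacle in genus $0$. The super-maximal representations of Deroin and Tholozan \cite{DT} exist for every $n\geq3$. They are not unitary, yet they have bounded orbits and underlie a variation of Hodge structure for every complex structure. Our proof takes the mechanism that governs these representations and runs it at all the places of a number field at once.

\subsection{Simple closed curves of infinite order}
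Let $G$ be the Zariski closure of the image of $\rho$, let $R$ be the solvable radical of $G^\circ$, and let $\g$ be the semisimple Lie algebra of $G^\circ/R$. The adjoint action defines
\[\bar\rho:\pi_1(\Sigma_{g,n})\to\Aut(\g).\]
We have $\g=0$ exactly when the image of $\rho$ is virtually solvable.

\begin{defi}
A puncture is \emph{active} if a loop around it has non trivial image under $\bar\rho$.
\end{defi}

Only active punctures can be bounded in number, since tensoring with a representation of finite image preserves finiteness of the orbit. If $G^\circ$ is irreducible on $\C^r$, a puncture is active if and only if its monodromy is not scalar. We write $T_\gamma$ for the Dehn twist along $\gamma$.

\begin{MonThm}\label{t:main}
For every $r$ there is an integer $N(r)$ with the following property. Let $\rho:\pi_1(\Sigma_{g,n})\to\GL_r(\C)$ be a representation whose image is not virtually solvable. Assume that $\rho$ has at least $N(r)$ active punctures, or that $g\geq N(r)$. Then there is a simple closed curve $\gamma$ such that
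\begin{itemize}
\item some eigenvalue of $\rho(\gamma)$ is not a root of unity;
\item the representations $\rho\circ T_\gamma^k$, $k\in\mathbb Z$, are pairwise non conjugate.
\end{itemize}
\end{MonThm}

The dependence on $r$ cannot be removed. Koberda and Santharoubane \cite{KS} constructed, in every genus $g\geq2$, linear representations that are not virtually solvable and send all simple closed curves to elements of finite order. The first item was known in rank $2$ and positive genus by Patel--Shankar--Whang \cite{PSW}.

\subsection{Finite orbits}
The second item answers the question raised above.

\begin{MonCoro}\label{c:finite}
In any genus, a representation of rank $r$ with finite mapping class group orbit has fewer than $N(r)$ active punctures. In particular, if $G^\circ$ is irreducible, fewer than $N(r)$ of its peripherals are non scalar.
\end{MonCoro}

The rigid Pochhammer local systems have rank $r$ and $r+1$ active punctures, so $N(r)$ grows at least linearly. Our bound is very large and we have not tried to optimize it. It does not recover the value $6$ in rank $2$. Likewise, what Theorem \ref{t:main} says about finite orbits in large genus is weaker than \cite{LLcanonical}; only the first item is new there.

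\subsection{Generic curves}
We call a complex curve of type $(g,n)$ \emph{generic} if its point in $\mathcal M_{g,n}$ lies on no proper subvariety defined over $\overline\Q$. The Grothendieck--Katz conjecture predicts that an algebraic flat bundle whose $p$-curvatures vanish for almost all primes $p$ has finite monodromy. On generic curves it was proved in rank $2$ in \cite{PSW}, building on a theorem of Shankar \cite{Shankar}.

\begin{MonCoro}\label{c:pcurvature}
The Grothendieck--Katz conjecture holds for all flat bundles of rank $r$ on a generic curve of genus $g\geq N(r)$.
\end{MonCoro}

Landesman and Litt \cite{LLgeometric} bounded the genus of a very general curve that carries a local system of geometric origin of given rank and infinite monodromy. We obtain the corresponding statement for punctures.

\begin{MonCoro}\label{c:geometric}
On a generic curve of any type, a local system of geometric origin of rank $r$ has fewer than $N(r)$ active punctures.
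\end{MonCoro}

\subsection{An adelic area inequality}
Let us recall the picture of \cite{DT}. A super-maximal representation sends no simple closed curve to a hyperbolic element, and this confines it to a compact set. Its area is additive along a pair-of-pants decomposition, each pair of pants contributes a non negative amount, and the total is at most $2\pi$ whatever the number of punctures. When $n$ is large, most pieces therefore carry almost no area.

We reproduce this scheme in any rank and at every place. The role of the area of a subsurface is played by the logarithm of the volume spanned by the images of its simple loops. This quantity increases with the subsurface, and it stays bounded when simple closed curves have eigenvalues of modulus $1$. At a single place there is no contradiction, as super-maximal representations show. Summing over all places, however, a piece of small area has small height, which is forbidden by Breuillard's height gap theorem \cite{Breuillard}.

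The precise statement is purely algebraic. Let $A\subset\End(\C^d)$ be a unital semisimple subalgebra of dimension $D$. We say that $S\subset A^\times$ is \emph{admissible} if it contains $1$, has at most $D+1$ elements and generates the algebra $A$, and if the right multiplication of $A$ by each $s\in S$ has determinant a root of unity. The normalized height $\hat h$ is recalled in subsection \ref{ss:heights}.

\begin{MonThm}\label{t:area}
Let $P\in A^\times$ and let $S_1,\dots,S_m$ be admissible sets, with $m>2D$. Assume that the eigenvalues of all the products
\[Ps_1s_2\cdots s_m,\qquad s_j\in S_j,\]
are roots of unity. For $D<j\leq m-D$, let $F_j$ be the set of right multiplications of $A$ by the elements of $S_j\cup S_j^{-1}$. Then in a suitable basis all the $F_j$ are contained in $\GL_D(\overline\Q)$, and
\begin{equation}\label{eq:area}
\sum_{j=D+1}^{m-D}\min\big(1,\hat h(F_j)\big)^2\leq 32\,D(D+1)\log d~.
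\end{equation}
\end{MonThm}

The right-hand side does not depend on $m$, nor on the orders of the roots of unity. The proof uses the strategy of \cite{DT} but none of its theorems. The idea of studying a finite orbit through all its Galois conjugates goes back at least to \cite{DM}, and is central in \cite{BGMW,PSW,LLcanonical,BM}.

To apply Theorem \ref{t:area} we need many disjoint subsurfaces on which the representation is large. They are constructed in Section \ref{s:chains}, in the spirit of the stabilization arguments of Conway--Parker and Fried--V\"olklein \cite{FV} and of Dunfield--Thurston \cite{DunfieldThurston} for finite groups.

\section{The adelic area inequality}\label{s:area}

This section is devoted to the proof of Theorem \ref{t:area}.

\subsection{Heights}\label{ss:heights}
Let $K$ be a number field. For a place $v$ of $K$, we let $|\cdot|_v$ extend the usual or the $p$-adic absolute value of $\Q$, and we put $w_v=[K_v:\Q_v]/[K:\Q]$. The archimedean weights add up to $1$, and the product formula reads $\sum_vw_v\log|x|_v=0$ for $x\in K^\times$.

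For a finite set $F\subset\GL_D(K)$, the joint spectral radius at $v$ is
\[R_v(F)=\lim_{k\to\infty}\ \max_{M_i\in F}\|M_1\cdots M_k\|_v^{1/k}.\]
It is at most $\max_{M\in F}\|M\|$, for the operator norm attached to any norm on $K_v^D$. The \emph{normalized height} of $F$ is
\[\hat h(F)=\sum_vw_v\log^+R_v(F).\]

\begin{CiteThm}[Breuillard, \cite{Breuillard}]
For every $D$ there is $\varepsilon(D)>0$ such that $\hat h(F)\geq\varepsilon(D)$ for every finite set $F\subset\GL_D(\overline\Q)$ generating a group that is not virtually solvable.
\end{CiteThm}

\subsection{Reduction to a number field}
We use the first $D$ sets to produce a basis of $A$, and the last $D$ sets to produce coordinates.

\begin{lem}\label{l:span}
The products $Ps_1\cdots s_D$ span $A$, and so do the products $s_{m-D+1}\cdots s_m$.
\end{lem}

\begin{proof}
Let $U_j$ be the span of the products $Ps_1\cdots s_j$. Since $1\in S_j$, we have $U_{j-1}\subset U_j$. If equality holds, then $U_{j-1}$ is stable under right multiplication by $S_j$, hence by $A$. As it contains the unit $P$, it equals $A$. So the dimension increases strictly until it reaches $D$. The second claim is symmetric.
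\end{proof}

Choose a basis $e_1,\dots,e_D$ of $A$ among the products $s_{m-D+1}\cdots s_m$. The trace form of $\C^d$ is non degenerate on the semisimple algebra $A$, so we may identify $A$ with $\C^D$ by
\[x\mapsto\big(\Tr(xe_1),\dots,\Tr(xe_D)\big).\]
For $D\leq j\leq m-D$, let $X_j\subset\C^D$ be the finite set of products $Ps_1\cdots s_j$. If $x\in X_j$, then $xe_i$ is one of the products considered in the theorem. Hence
\begin{equation}\label{eq:coordinates}
\text{each coordinate of each $x\in X_j$ is a sum of $d$ roots of unity.}
\end{equation}
Let $K$ be a cyclotomic field containing all these roots of unity.

For $D<j\leq m-D$ and $s\in S_j$, the right multiplication $M_s$ maps $X_{j-1}$ into $X_j$. Both sets lie in $K^D$ and span it, so $M_s\in\GL_D(K)$. This proves the first assertion of the theorem. Note that $|\det M_s|_v=1$ at every place.

Finally, we fix a basis $f_1,\dots,f_D$ contained in $X_D$ and set
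\[\delta=\det(f_1,\dots,f_D)\in K^\times.\]

\subsection{Local areas}
We now attach to each index $D<j\leq m-D$ and each place $v$ a number $a_{j,v}\geq0$, which we think of as the area of the $j$-th piece at $v$.

\subsubsection*{Archimedean places.}
Embed $K$ in $\C$ according to $v$, and define positive definite Hermitian matrices by
\[Q_D=\frac1D\sum_{i=1}^Df_if_i^*,\qquad Q_j=\frac1{|S_j|}\sum_{s\in S_j}M_sQ_{j-1}M_s^*.\]
We put
\[a_{j,v}=\tfrac12\log\det Q_j-\tfrac12\log\det Q_{j-1}.\]

\begin{lem}\label{l:arch}
We have $\log\cosh\big(\log^+R_v(F_j)\big)\leq(D+1)\,a_{j,v}$, and in particular $a_{j,v}\geq0$. Moreover
\[\sum_ja_{j,v}\leq2D\log d-\log|\delta|_v~.\]
\end{lem}

\begin{proof}
Write $Q=Q_{j-1}$ and $p=|S_j|$. If $p=1$ the first inequality is trivial. Otherwise fix $s\neq1$ in $S_j$, and let $e^{t_1},\dots,e^{t_D}$ be the singular values of $Q^{-1/2}M_sQ^{1/2}$. Since $|\det M_s|_v=1$ we have $\sum t_i=0$, and therefore
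\[\det\frac{Q+M_sQM_s^*}2=\det Q\cdot\prod_i\frac{1+e^{2t_i}}2=\det Q\cdot\prod_i\cosh t_i~.\]
The matrix $Q_j$ is a convex combination of $\frac12(Q+M_sQM_s^*)$, with weight $2/p$, and of matrices with the same determinant as $Q$. The concavity of $\log\det$ gives
\[a_{j,v}\geq\frac1p\sum_i\log\cosh t_i~.\]
For the norm $x\mapsto(x^*Q^{-1}x)^{1/2}$, which does not depend on $s$, the operators $M_s^{\pm1}$ have norm at most $\exp(\max_i|t_i|)$. As $p\leq D+1$, the first inequality follows.

By induction, $Q_j$ is a convex combination of matrices $xx^*$ with $x\in X_j$. By \eqref{eq:coordinates} its diagonal entries are at most $d^2$, so $\det Q_j\leq d^{2D}$ by Hadamard's inequality. On the other hand $\det Q_D=D^{-D}|\delta|_v^2$, and $D\leq d^2$. The sum of the $a_{j,v}$ telescopes, and we get the second inequality.
\end{proof}

\subsubsection*{Finite places.}
Let $\mathcal O_v$ be the valuation ring of $K_v$, and define lattices in $K_v^D$ by
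\[L_D=\sum_{i=1}^D\mathcal O_vf_i,\qquad L_j=\sum_{s\in S_j}M_sL_{j-1}\supset L_{j-1}.\]
Denote by $|L|$ the absolute value of the determinant of a basis of $L$, and put
\[a_{j,v}=\log|L_j|-\log|L_{j-1}|\geq0.\]

\begin{lem}\label{l:finite}
We have $\log^+R_v(F_j)\leq a_{j,v}$ and $\sum_ja_{j,v}\leq-\log|\delta|_v$.
\end{lem}

\begin{proof}
Let $s\in S_j$. The lattices $L_{j-1}$ and $M_sL_{j-1}$ are contained in $L_j$ and have the same volume. By Cramer's rule, there is $\lambda\in K_v$ with $\log|\lambda|_v=a_{j,v}$ such that $L_j\subset\lambda L_{j-1}$ and $L_j\subset\lambda M_sL_{j-1}$. Thus $M_s^{\pm1}L_{j-1}\subset\lambda L_{j-1}$, which gives the first inequality.

The lattice $L_j$ is generated by elements of $X_j$, so $L_j\subset\mathcal O_v^D$ by \eqref{eq:coordinates}, and $|L_j|\leq1$. Since $|L_D|=|\delta|_v$, the second inequality follows.
\end{proof}

\subsection{The global inequality}
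Define the total area of the $j$-th piece by $a_j=\sum_vw_va_{j,v}$. This is a finite sum by Lemma \ref{l:finite}. When we add the local bounds, the product formula eliminates $\delta$ and leaves
\begin{equation}\label{eq:total}
\sum_ja_j\leq2D\log d~.
\end{equation}

It remains to compare area and height. Put $c=(D+1)a_j$, and let $t$ be the archimedean part of $\hat h(F_j)$. Lemma \ref{l:arch} and the convexity of $\log\cosh$ give $\cosh t\leq e^c$. Hence
\[e^t\leq e^c\big(1+\sqrt{1-e^{-2c}}\big)\leq e^c\big(1+\sqrt{2c}\big),\]
and $t\leq c+\sqrt{2c}$. By Lemma \ref{l:finite}, the finite places contribute at most $a_j\leq c$. So
\[\hat h(F_j)\leq2c+\sqrt{2c}~.\]
Let $\eta=\min(1,\hat h(F_j))$. If we had $c<\eta^2/16$, this would give $\hat h(F_j)<\eta/8+\eta/\sqrt8\leq\eta$, which is absurd. Therefore $\eta^2\leq16(D+1)a_j$. Together with \eqref{eq:total}, this proves Theorem \ref{t:area}. \qed

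\medskip

The group generated by $F_j$ is anti-isomorphic to the group generated by $S_j$. Breuillard's theorem thus yields the following.

\begin{prop}\label{p:bound}
For every $d$ there is an integer $m(d)$ with the following property. Let $A\subset\End(\C^d)$ be a unital semisimple subalgebra, let $P\in A^\times$, and let $S_1,\dots,S_{m(d)}$ be admissible sets, none of which generates a virtually solvable group. Then some product $Ps_1\cdots s_{m(d)}$, with $s_j\in S_j$, has an eigenvalue that is not a root of unity.
\end{prop}

\section{Chains of loops}\label{s:chains}

In this section we cut out of the surface many disjoint discs on which the representation is large. We write $\Sigma=\Sigma_{g,n}$ and fix a base point $*$.

\subsection{Definition and moves}

\begin{defi}
Take $k$ embedded arcs joining $*$ to distinct punctures, disjoint away from $*$, and numbered according to their cyclic order at $*$. Let $z_i\in\pi_1(\Sigma)$ be the loop that follows the $i$-th arc, turns once positively around the puncture and comes back. We call $(z_1,\dots,z_k)$ a \emph{chain}.
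\end{defi}

A regular neighborhood $\Delta$ of the union of the arcs is a disc with $k$ punctures. Orientations are chosen so that $z_1\cdots z_k$ represents the simple closed curve $\partial\Delta$. The sector at $*$ between the last arc and the first one is called the \emph{outer sector}.

\begin{lem}\label{l:moves}
Let $(z_1,\dots,z_k)$ be a chain.
\begin{enumerate}
\item Every subsequence is a chain.
\item Replacing $(z_i,z_{i+1})$ by $(z_iz_{i+1}z_i^{-1},z_i)$ gives a chain.
\item There is a set $Y$ which, together with the $z_i$, generates $\pi_1(\Sigma)$, and such that for all $y\in Y$ and all $j$,
\[(z_1,\dots,z_j,\ yz_{j+1}y^{-1},\dots,yz_ky^{-1})\]
is a chain.
\end{enumerate}
\end{lem}

\begin{proof}
The first point is clear, and the second is the usual effect of a half twist in $\Delta$.

The fundamental group of $\Sigma\setminus\Delta$ is generated by simple loops based at a point of $\partial\Delta$. By van Kampen's theorem, $\pi_1(\Sigma)$ is thus generated by the $z_i$ and by simple loops $y$ that meet the arcs only at $*$ and have both ends in the outer sector. Orient each such $y$ so that its terminal end is the one adjacent to the $k$-th arc.

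Replace the arcs of index $j+1,\dots,k$ by parallel copies of $y$ followed by the old arcs. These arcs form a bundle adjacent to the terminal end of $y$, so the concatenations can be pushed off $*$ without crossing each other or the first $j$ arcs. Since $\Sigma$ is oriented, the new arcs leave $*$ in the same cyclic order. They define the announced chain.
\end{proof}

\subsection{Zariski density from linear spans}
Let $\g\neq0$ be a complex semisimple Lie algebra. We identify $\g$ with the Lie algebra of $\Aut(\g)$. For an ideal $\mathfrak a$, we denote by $\Inn(\mathfrak a)\subset\Aut(\g)$ the connected subgroup with Lie algebra $\mathfrak a$. It is semisimple with trivial center.

By Jordan's theorem, there is an integer $J$ such that every finite subgroup of $\GL_k(\C)$, $k\leq\dim\g$, has an abelian normal subgroup of index at most $J$. We set
\[W=\g\oplus\g^{\otimes J},\qquad d=\dim W,\]
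and from now on regard $\Aut(\g)$ as a subset of $\End(W)$.

\begin{lem}\label{l:dense}
Let $\Lambda$ be a subgroup of $\Aut(\g)$ whose linear span in $\End(W)$ contains $\Inn(\mathfrak a)$. Then the Zariski closure of $\Lambda$ contains $\Inn(\mathfrak a)$.
\end{lem}

\begin{proof}
Every $\Lambda$-invariant subspace of $W$ is invariant under $\Inn(\mathfrak a)$. This applies to the Lie algebra $\mathfrak l\subset\g$ of the Zariski closure of $\Lambda$. So if $\mathfrak s$ is a simple ideal of $\mathfrak a$, then $[\mathfrak s,\mathfrak l]$ is an ideal of $\mathfrak s$ contained in $\mathfrak l$. Either $\mathfrak s\subset\mathfrak l$ or $[\mathfrak s,\mathfrak l]=0$.

Assume the latter, and let $\mathfrak b$ be the sum of the $\Lambda$-translates of $\mathfrak s$. Then $[\mathfrak b,\mathfrak l]=0$, so $\Lambda$ acts on $\mathfrak b$ through a finite group. The irreducible representations of this group have dimension at most $J$. Hence $\mathfrak b^{\otimes J}$ is a direct sum of subspaces of dimension at most $J$, invariant under $\Lambda$ and thus under $\mathfrak s$. But $\mathfrak s^{\otimes J}$ contains the irreducible $\mathfrak s$-module whose highest weight is $J$ times the highest root, and this module has dimension at least $2J+1$. This is a contradiction.
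\end{proof}

\subsection{Many blocks with the same algebra}
Let $\rho:\pi_1(\Sigma)\to\Aut(\g)$ be a representation. A \emph{chain of blocks} $(B_1,\dots,B_m)$ is a chain cut into consecutive subsequences $B_j$. The \emph{algebra of a block} is the unital subalgebra of $\End(W)$ generated by the images of its entries. It is also the linear span of the group they generate.

\begin{prop}\label{p:blocks}
For every $m$ there is an integer $N=N(m,d)$ with the following property. If at least $N$ peripherals have non trivial image, there is a chain of $m$ blocks that all have the same algebra $A$, where $\dim A\geq2$ and $A$ is normalized by $\rho(\pi_1(\Sigma))$.
\end{prop}

\begin{proof}
Set $t_{d^2+1}=m$ and $t_\ell=2t_{\ell+1}^2$ for $2\leq\ell\leq d^2$, and take $N=t_2$. Suppose that the conclusion fails. We show by induction on $\ell$ that there is a chain of $t_\ell$ blocks whose algebras have dimension at least $\ell$. For $\ell=d^2+1$ this is absurd.

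A non trivial automorphism of $\g$ is not scalar. So for $\ell=2$ we take blocks consisting of one loop each, around $N$ punctures with non trivial monodromy.

Assume the claim for $\ell$, and write $t=t_{\ell+1}$. Gather the $2t^2$ blocks into $t$ groups of $2t$ consecutive blocks. If each group generates an algebra of dimension at least $\ell+1$, the groups are the blocks we need.

Otherwise, one group $(B_1,\dots,B_{2t})$ generates an algebra $A$ of dimension $\ell$. Then each of its blocks has algebra $A$. Since $2t\geq m$ and the conclusion fails, $A$ is not normalized by the image of $\rho$. Apply Lemma \ref{l:moves}(3) to the chain $(B_1,\dots,B_{2t})$. The images of its entries lie in $A$ and normalize it, so there is $y\in Y$ with
\[A':=\rho(y)A\rho(y)^{-1}\neq A.\]
We obtain a chain $(B_1,\dots,B_t,B'_{t+1},\dots,B'_{2t})$ whose first $t$ blocks have algebra $A$, and whose last $t$ blocks have algebra $A'$.

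Merge the two middle blocks $B_t$ and $B'_{t+1}$, and bring the result to the front using Lemma \ref{l:moves}(2). This conjugates all its entries by one element, and leaves the other entries unchanged. Now $B_{t-1}$ and $B'_{t+2}$ are adjacent, and we repeat the operation with the remaining blocks. We end with a chain of $t$ blocks, each of whose algebras is conjugate to the algebra generated by $A$ and $A'$. The latter has dimension at least $\ell+1$.
\end{proof}

\section{Simple closed curves of infinite order}

We now prove Theorem \ref{t:main}.

\subsection{Reduction to the adjoint representation}
The theorem is a consequence of the following statement, proved in the next two subsections.

\begin{prop}\label{p:adjoint}
Let $\g\neq0$ be a complex semisimple Lie algebra. There is an integer $N(\g)$ with the following property. Let $\rho:\pi_1(\Sigma_{g,n})\to\Aut(\g)$ be a representation whose Zariski closure $H$ contains $\Inn(\g)$. Assume that at least $N(\g)$ peripherals have non trivial image, or that $g\geq N(\g)$. Then there is a simple closed curve $\gamma$ such that $\rho(\gamma)$ has an eigenvalue that is not a root of unity, and such that $\rho\circ T_\gamma^k$ is not conjugate to $\rho$ in $\Aut(\g)$ for any $k\neq0$.
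\end{prop}

Indeed, there are finitely many semisimple Lie algebras of dimension at most $r^2$, and we let $N(r)$ be the largest of the corresponding $N(\g)$. Given $\rho$ as in Theorem \ref{t:main}, apply the proposition to $\bar\rho$. Since $\g$ is a subquotient of the $G$-module $\End(\C^r)$, the eigenvalues of $\bar\rho(\gamma)$ are ratios of eigenvalues of $\rho(\gamma)$. This gives the first item.

Suppose that $u\in\GL_r(\C)$ conjugates $\rho$ to $\rho\circ T_\gamma^k$. These representations have the same image, so $u$ normalizes $G$. It induces an automorphism of $\g$ conjugating $\bar\rho$ to $\bar\rho\circ T_\gamma^k$, whence $k=0$. This gives the second item.

\subsection{The case of many punctures}\label{ss:punctures}
Let $W$ and $d$ be as in Section \ref{s:chains}. Put $m=m(d)$, as in Proposition \ref{p:bound}, and $N_0=N(m+2,d)$, as in Proposition \ref{p:blocks}. Assume that at least $N_0$ peripherals have non trivial image. We get a chain of blocks
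\[(B_0,B_1,\dots,B_m,B_{m+1})\]
with a common algebra $A$, of dimension $D\geq2$, which is normalized by $H$.

\subsubsection*{The blocks are large.}
The set $H_1=H\cap A$ is a closed normal subgroup of $H$. It contains the images of all the entries of the chain, so it spans $A$ and is not trivial. It is not finite either: a finite normal subgroup would be centralized by $\Inn(\g)$, whose centralizer in $\Aut(\g)$ is trivial. Hence $H_1^\circ=\Inn(\mathfrak a)$ for some ideal $\mathfrak a\neq0$.

We draw three consequences.
\begin{itemize}
\item The group $H_1$ is reductive, so $A$ is semisimple.
\item Every character of $H_1$ has finite order. This applies to the determinant of the right multiplication on $A$.
\item By Lemma \ref{l:dense}, a subgroup of $H_1$ that spans $A$ has Zariski closure containing $H_1^\circ$. In particular, it is not virtually solvable.
\end{itemize}

\subsubsection*{Construction of the curve.}
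For $1\leq j\leq m$, select at most $D$ entries of $B_j$ whose images generate the algebra $A$. Let $S_j$ consist of these images and of $1$. By the above, $S_j$ is admissible and does not generate a virtually solvable group. Let $P$ be the image of the ordered product of the entries of $B_0$.

By Proposition \ref{p:bound}, some product $Ps_1\cdots s_m$ has an eigenvalue on $W$, hence also on $\g$, that is not a root of unity. This product is the image of the product of a subchain, made of $B_0$ and of at most one entry from each of $B_1,\dots,B_m$. It is therefore equal to $\rho(\gamma)$, where $\gamma$ is the boundary of the punctured disc $\Delta$ of this subchain. Note that $\rho(\gamma)\in H_1$.

\subsubsection*{The twist has infinite orbit.}
The arcs of $B_{m+1}$ leave $*$ in the outer sector of the subchain. Move the base point to $\gamma$ within this sector. Then the entries of $B_0$ belong to $\pi_1(\Delta)$ and those of $B_{m+1}$ belong to $\pi_1(\Sigma\setminus\Delta)$. So the images of both groups have Zariski closure containing $H_1^\circ$.

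The twist $T_\gamma$ acts trivially on $\pi_1(\Sigma\setminus\Delta)$, and by conjugation by $\gamma^{\pm1}$ on $\pi_1(\Delta)$. Suppose that $\rho\circ T_\gamma^k=u\rho u^{-1}$ with $k\neq0$. Looking outside $\Delta$, we see that $u$ centralizes $H_1^\circ$. Looking inside, we see that $u^{-1}\rho(\gamma)^{\pm k}$ does too. So $\rho(\gamma)^k$ lies in the centralizer of $H_1^\circ$ in $H_1$. This centralizer is finite, because $H_1^\circ$ has finite index and trivial center. Thus $\rho(\gamma)$ has finite order, which contradicts the choice of $\gamma$.

\subsection{The case of large genus}
Assume now that $g\geq N_0+d^2$. We reduce to the previous case by cutting handles.

Every peripheral curve bounds a pair of pants together with two non separating curves. So $\pi_1(\Sigma)$ is normally generated by non separating simple closed curves, and one of them, say $c_1$, has non trivial image. Complete it into a system $c_1,\dots,c_g$ of disjoint curves with connected complement. If $\rho(c_i)=1$, replace $c_i$ by a band sum of $c_i$ and $c_1$. The complement stays connected, and the image of the new curve is conjugate to $\rho(c_1)^{\pm1}$. We may thus assume that no $c_i$ has trivial image.

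The group $\pi_1(\Sigma)$ is generated by the fundamental group of the complement of the $c_i$ and by loops $b_1,\dots,b_g$, where $b_i$ crosses $c_i$ once and misses the other curves. We can choose a set $I$ of at most $d^2$ indices such that the images of the first group and of the $b_i$, $i\in I$, generate the same subalgebra of $\End(W)$ as the whole image of $\rho$. This subalgebra is Zariski closed, so it contains $\Inn(\g)$.

Let $\Sigma'$ be the complement in $\Sigma$ of the curves $c_i$, $i\notin I$. It is a connected punctured surface, and at least $2(g-d^2)\geq N_0$ of its peripherals have non trivial image. By Lemma \ref{l:dense}, the Zariski closure of $\rho(\pi_1(\Sigma'))$ contains $\Inn(\g)$. So subsection \ref{ss:punctures} applies to $\Sigma'$ and provides a simple closed curve $\gamma\subset\Sigma'$. A conjugacy between $\rho$ and $\rho\circ T_\gamma^k$ would restrict to $\pi_1(\Sigma')$, so $\gamma$ has both required properties in $\Sigma$.

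Proposition \ref{p:adjoint} therefore holds with $N(\g)=N_0+d^2$, and Theorem \ref{t:main} is proved. \qed

\section{Applications}

\subsection{Finite orbits}

\begin{proof}[Proof of Corollary \ref{c:finite}]
If the image of $\rho$ is virtually solvable, there is no active puncture. Otherwise, the bound follows from the second item of Theorem \ref{t:main}.

Assume that $G^\circ$ is irreducible. Then it is reductive with scalar center, so its derived group is irreducible and has Lie algebra $\g$. An element of $G$ acting trivially on $\g$ commutes with this derived group, and is scalar by Schur's lemma. So every non scalar peripheral is active.
\end{proof}

\subsection{The $p$-curvature conjecture}
We rely on two known results. In both, $(E,\nabla)$ is an algebraic flat bundle on a smooth complex curve $C$, whose $p$-curvatures vanish for almost all $p$.

\begin{CiteThm}[Shankar, \cite{Shankar}]
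If $C$ is generic, the monodromy of $(E,\nabla)$ along every simple closed curve has finite order.
\end{CiteThm}

\begin{CiteThm}[Chudnovsky--Chudnovsky, Bost, Andr\'e, \cite{CC,Bost,Andre}]
If the monodromy group of $(E,\nabla)$ is virtually solvable, it is finite.
\end{CiteThm}

\begin{proof}[Proof of Corollary \ref{c:pcurvature}]
By Shankar's theorem, the monodromy representation is totally quasi-unipotent. Since $g\geq N(r)$, the first item of Theorem \ref{t:main} shows that its image is virtually solvable. It is then finite by the second theorem.
\end{proof}

\subsection{Local systems of geometric origin}
Recall that a local system $\mathbb V$ on $C$ is of geometric origin if, over a dense Zariski open set $U\subset C$, it is a direct summand of $R^if_*\C$ for some smooth projective morphism $f$ onto $U$.

\begin{proof}[Proof of Corollary \ref{c:geometric}]
We recall the standard argument showing that $\mathbb V$ has a finite orbit (compare \cite{LLcanonical}). The curve $C$, the set $U$ and the morphism $f$ are defined over a finitely generated field. They spread out over a smooth connected variety $B$, which dominates $\mathcal M_{g,n}$ because $C$ is generic. After shrinking $B$, the family of open curves is topologically locally trivial, and $R^if_*\C$ extends to a local system on its total space.

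It follows that $\pi_1(B)$ preserves the isomorphism class of $R^if_*\C$ on $U$, and permutes the finitely many isomorphism classes of its direct summands. Since $\pi_1(U)\to\pi_1(C)$ is onto, $\mathbb V$ is determined by its restriction to $U$. The image of $\pi_1(B)$ in the pure mapping class group of $C$ has finite index, so the orbit of $\mathbb V$ is finite. We conclude by Corollary \ref{c:finite}.
\end{proof}

\begin{thebibliography}{BGMW}

\bibitem[And]{Andre} Y.~Andr\'e, \emph{Sur la conjecture des $p$-courbures de Grothendieck--Katz et un probl\`eme de Dwork}, in Geometric aspects of Dwork theory, de Gruyter, 2004.

\bibitem[BGMW]{BGMW} I.~Biswas, S.~Gupta, M.~Mj, J.~P.~Whang, \emph{Surface group representations in $\mathrm{SL}_2(\C)$ with finite mapping class orbits}, Geom. Topol. 26 (2022).

\bibitem[Bos]{Bost} J.-B.~Bost, \emph{Algebraic leaves of algebraic foliations over number fields}, Publ. Math. IH\'ES 93 (2001).

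\bibitem[Bre]{Breuillard} E.~Breuillard, \emph{A height gap theorem for finite subsets of $\GL_d(\overline\Q)$ and nonamenable subgroups}, Ann. of Math. 174 (2011).

\bibitem[BLM]{BLM} S.~Bronstein, T.~Le Fils, A.~Maret, \emph{Pure mapping class group fixed points in $\mathrm{PU}(2,1)$}, arXiv:2611.09874.

\bibitem[BM]{BM} S.~Bronstein, A.~Maret, \emph{Tykhyy's conjecture on finite mapping class group orbits}, arXiv:2409.04379.

\bibitem[CC]{CC} D.~V.~Chudnovsky, G.~V.~Chudnovsky, \emph{Applications of Pad\'e approximations to the Grothendieck conjecture on linear differential equations}, Lecture Notes in Math. 1135, Springer, 1985.

\bibitem[DT]{DT} B.~Deroin, N.~Tholozan, \emph{Super-maximal representations from fundamental groups of punctured spheres to $\mathrm{PSL}(2,\mathbb R)$}, arXiv:1604.00330.

\bibitem[DM]{DM} B.~Dubrovin, M.~Mazzocco, \emph{Monodromy of certain Painlev\'e-VI transcendents and reflection groups}, Invent. Math. 141 (2000).

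\bibitem[DuT]{DunfieldThurston} N.~Dunfield, W.~Thurston, \emph{Finite covers of random $3$-manifolds}, Invent. Math. 166 (2006).

\bibitem[FV]{FV} M.~Fried, H.~V\"olklein, \emph{The inverse Galois problem and rational points on moduli spaces}, Math. Ann. 290 (1991).

\bibitem[KS]{KS} T.~Koberda, R.~Santharoubane, \emph{Quotients of surface groups and homology of finite covers via quantum representations}, Invent. Math. 206 (2016).

\bibitem[LLL]{LLL} Y.~H.~J.~Lam, A.~Landesman, D.~Litt, \emph{Finite braid group orbits on $\mathrm{SL}_2$-character varieties}, arXiv:2308.01376.

\bibitem[LL1]{LLcanonical} A.~Landesman, D.~Litt, \emph{Canonical representations of surface groups}, Ann. of Math. 199 (2024).

\bibitem[LL2]{LLgeometric} A.~Landesman, D.~Litt, \emph{Geometric local systems on very general curves and isomonodromy}, J. Amer. Math. Soc. 37 (2024).

\bibitem[LT]{LT} O.~Lisovyy, Y.~Tykhyy, \emph{Algebraic solutions of the sixth Painlev\'e equation}, J. Geom. Phys. 85 (2014).

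\bibitem[Lit]{Litt} D.~Litt, \emph{Motives, mapping class groups, and monodromy}, arXiv:2409.02234.

\bibitem[PSW]{PSW} A.~Patel, A.~N.~Shankar, J.~P.~Whang, \emph{The rank two $p$-curvature conjecture on generic curves}, Adv. Math. 386 (2021).

\bibitem[Sha]{Shankar} A.~N.~Shankar, \emph{The $p$-curvature conjecture and monodromy around simple closed loops}, Duke Math. J. 167 (2018).

\bibitem[Tyk]{Tykhyy} Y.~Tykhyy, \emph{Finite orbits of monodromies of rank two Fuchsian systems}, Anal. Math. Phys. 12 (2022).

\end{thebibliography}

\end{document}
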